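\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ra}{\Rightarrow}
\newcommand{\md}{\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Exp}{Exp}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{asmp}{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{exm}{Example}

\begin{document}

\title[Stationary Distributions and Domains of Attraction]{Stationary Distributions and Domains of Attraction for Infinite Systems of Competing Brownian Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

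\begin{abstract}
Consider infinitely many Brownian particles on the line, with drift and diffusion coefficients determined by rank. We find all stationary distributions of the gap process, and the exact domain of attraction of each extremal one. For the infinite Atlas model, every stationary distribution is a mixture of the measures $\pi_a=\bigotimes_k\Exp(2+ka)$, $a\ge0$, as conjectured by Sarantsev and Tsai (2017). The gaps converge to $\pi_a$ if and only if the initial positions satisfy $(\log n)/x_n\to a$. The results extend to bounded coefficients with convergent averages, including asymmetric collisions. No product form is needed.
\end{abstract}

\maketitle

\section{Introduction}

Fix drift coefficients $g_k\in\R$, diffusion coefficients $\si_k^2>0$, and parameters of collision $q_k^\pm\in(0,1)$ with $q^+_{k+1}+q^-_k=1$. Let $B_1,B_2,\ldots$ be independent standard Brownian motions. We study ranked particles $Y_1\le Y_2\le\ldots$ governed by
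\begin{equation}\label{eq:sde}
Y_k(t)=x_k+g_kt+\si_kB_k(t)+q_k^+L_{k-1}(t)-q_k^-L_k(t),\qquad k\ge1.
\end{equation}
Here $L_0=0$, and $L_k$ is a continuous nondecreasing process which starts from zero and grows only when the {\it gap} $Z_k=Y_{k+1}-Y_k$ vanishes. We normalize $x_1=0$ and identify a configuration $x$ with its sequence of gaps. Collisions are {\it symmetric} if $q_k^\pm=1/2$. The {\it infinite Atlas model} has symmetric collisions, $\si_k=1$, $g_1=1$, and $g_k=0$ for $k\ge2$. Two questions arise about the gap process $Z=(Z_k)_{k\ge1}$.

\smallskip
(a) What are its stationary distributions?

(b) From which initial configurations does $Z(t)$ converge to a given one?
\smallskip

The following answers were known.

\smallskip
(a) For the Atlas model, the measures
$$
\pi_a=\bigotimes_{k\ge1}\Exp(2+ka),\qquad a\ge0,
$$
are stationary. This is due to \textsc{Pal} and \textsc{Pitman} \cite{PP} for $a=0$, and to \textsc{Sarantsev} and \textsc{Tsai} \cite{ST} for $a>0$. The latter paper treats square-summable drifts, and conjectures that mixtures of such measures exhaust the stationary distributions. \textsc{Banerjee} and \textsc{Budhiraja} \cite{BB24} proved that these measures are extremal and, under an integrability condition, are the only stationary product measures. For independent particles, a classification was obtained by \textsc{Ruzmaikina} and \textsc{Aizenman} \cite{RA}. For general parameters, \textsc{Sarantsev} \cite{S} constructed one stationary distribution $\pi$, which in the Atlas model is $\pi_0$.

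\smallskip
(b) By \cite[Theorem 4.7]{S}, $Z(t)$ converges to $\pi$ if $Z(0)$ stochastically dominates $\pi$. For the Atlas model, \textsc{Dembo}, \textsc{Jara} and \textsc{Olla} \cite{DJO} proved convergence to $\pi_0$ under conditions which force $x_n$ to grow faster than $\sqrt n$. In \cite{BB22}, the {\it time averages} of the law of $Z(t)$ were shown to converge to $\pi_0$ under a condition which forces $x_n\gg\sqrt n\log n$. The same paper proves their convergence to $\pi_a$, $a>0$, for certain perturbations of $\pi_a$ whose $\ell^1$-size on the first $n$ gaps is $o(\log n/\log\log n)$.

\smallskip
We answer both questions. Here is the result for the Atlas model, on its usual state space of configurations with $\sum_ne^{-\alpha x_n^2}<\infty$ for all $\alpha>0$.

\begin{thm}\label{thm:atlas}
Consider the infinite Atlas model.

(i) The stationary distributions of the gap process are exactly the mixtures $\int\pi_a\,m(\md a)$, where $m$ is a probability measure on $[0,\infty)$.

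(ii) Let $a\ge0$, and start the system from $x$. Then $Z(t)\Ra\pi_a$ as $t\to\infty$ if and only if $(\log n)/x_n\to a$ as $n\to\infty$.
\end{thm}

Random initial configurations are handled by conditioning. In particular, the hypotheses of \cite{BB22} give convergence without time averaging, which was asked there for $a=0$. It was conjectured in \cite[Section 2]{BB22} that attraction to $\pi_a$ requires the first $n$ initial gaps to be within $\ell^1$-distance $o(\log n)$ of a sample from $\pi_a$. This is not so: the gaps $z_{2k-1}=0$, $z_{2k}=1/(ak)$ satisfy the condition in (ii).

Theorem~\ref{thm:atlas} is a special case of Theorem~\ref{thm:main}, which allows rank-dependent diffusion coefficients and asymmetric collisions. There the extremal stationary distributions have no explicit form in general, and we construct them.

Our method is to compare the system with a finite one whose particles all start from the same point. The difference between the two is unimodal in the rank. As a result, the speed of the bottom particle over long times controls the gaps at a single time. This idea adapts the stretching argument of \textsc{Kolmogorov}, \textsc{Petrovskii} and \textsc{Piskunov} \cite{KPP}; see also \cite{Bramson,BT}. Synchronous couplings, with local times measuring the contraction of gaps, were used for this problem in \cite{BB22}. Derivatives of the Atlas dynamics, which enter Lemma~\ref{lem:var}, were studied in \cite{BBr}.

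\subsection{Organization of the paper}
Section 2 collects background. Section 3 states the comparison results, and Section 4 the main theorems. Section 5 contains the proofs. The Appendix proves two estimates on the positions of the lowest particles.

\section{Background: finite and infinite systems}

\subsection{Notation}
We write $\Ra$ for weak convergence in the product topology, and $\preceq$ for stochastic domination. ``With high probability'' means with probability tending to one. Systems which we compare are driven by the same Brownian motions. Define {\it masses} by $w_1=1$ and $w_{k+1}=w_kq_k^-/q^+_{k+1}$, and let
$$
W_n=\sum_{k\le n}w_k,\qquad \ol g_n=\frac1{W_n}\sum_{k\le n}w_kg_k,\qquad \ol s_n=\frac1{W_n}\sum_{k\le n}w_k\si_k^2,\qquad v_*=\inf_n\ol g_n .
$$
For symmetric collisions, $W_n=n$. Put $\ol\si=\sup_k\si_k$. The following is assumed throughout.

\begin{asmp}\label{A1}
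The sequences $(g_k)$, $(\si_k)$, $(w_k)$ are bounded.
\end{asmp}

The masses are bounded if $q_k^+\ge1/2$ for large $k$, which is the hypothesis of \cite{S}. The next condition is in force only where stated.

\begin{asmp}\label{A2}
$W_n\to\infty$, $\ol g_n\to g$, and $\ol s_n\to\si^2>0$.
\end{asmp}

Put $\La_k=w_kq_k^-L_k$, and call $X_k(t)=x_k+g_kt+\si_kB_k(t)$ the {\it drivers}. Then \eqref{eq:sde} reads
\begin{equation}\label{eq:mass}
Y_k=X_k+(\La_{k-1}-\La_k)/w_k .
\end{equation}
Hence $A_n=W_n^{-1}\sum_{k\le n}w_kY_k$, which lies between $Y_1$ and $Y_n$, satisfies
\begin{equation}\label{eq:A}
A_n(t)=A_n(0)+\ol g_nt+\frac1{W_n}\sum_{k\le n}w_k\si_kB_k(t)-\frac{\La_n(t)}{W_n}.
\end{equation}
It also follows from \eqref{eq:mass} that
\begin{equation}\label{eq:gap}
Z_k-(X_{k+1}-X_k)\ \text{ is nonincreasing on any interval where $\La_k$ is constant.}
\end{equation}

\subsection{Finite systems}
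An {\it $N$-system} is an ordered solution of \eqref{eq:mass}, $k\le N$, with $\La_N=0$. We use the following facts, which hold for arbitrary continuous drivers with ordered initial values. See \cite[Section 2.1]{KPS} for (F1), \cite[Section 3]{S2} for (F2) and (F3), and \cite[Theorem 7.2]{CY} for (F4).

\smallskip
(F1) The solution exists, is unique, and is a Lipschitz function of the drivers in the uniform norm on $[0,T]$. Adding one function to all drivers adds it to all particles.

(F2) If $X'(0)\ge X(0)$ and $X'-X$ is nondecreasing, then $Y'\ge Y$.

(F3) If $Z'(0)\ge Z(0)$ and every $(X'_{k+1}-X'_k)-(X_{k+1}-X_k)$ is nondecreasing, then $Z'\ge Z$, and $\La-\La'$ is nondecreasing.

(F4) $\La$ is the smallest continuous nondecreasing function, starting from zero, for which the right-hand sides of \eqref{eq:mass} are ordered.
\smallskip

The lowest $n$ particles of a larger system form an $n$-system with top driver $X_n-\La_n/w_n$. So removing the particles above rank $n$ raises the others, enlarges their gaps, and reduces the increments of $\La$.

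If $\ol g_k>\ol g_N$ for all $k<N$, the gaps of the Brownian $N$-system converge, from any initial condition, to their unique stationary distribution $\pi^{(N)}$; see \cite[Proposition 2.1]{S}. In stationarity, the increments of $A_k-A_N$ have mean zero, so $\E\La_k(t)=W_k(\ol g_k-\ol g_N)t$.

Let $\theta>0$ and $c_k=-\theta g_k+\theta^2\si_k^2/2$. Interior collision terms cancel in It\^o's formula, and
\begin{equation}\label{eq:ito}
\md\sum_{k\le n}w_ke^{-\theta Y_k}=\sum_{k\le n}w_kc_ke^{-\theta Y_k}\,\md t+\theta e^{-\theta Y_n}\md\La_n+\md M,
\end{equation}
where $M$ is a local martingale. Summation by parts gives
\begin{equation}\label{eq:abel}
\sum_{k\le n}w_kc_kU_k\le-\gamma\sum_{k\le n}w_kU_k\quad\text{if }U_1\ge\ldots\ge U_n\ge0,\qquad\gamma:=\theta v_*-\theta^2\ol\si^2/2 .
\end{equation}
Thus every $N$-system satisfies
\begin{equation}\label{eq:crude}
\E e^{-\theta Y_1(t)}\le e^{-\gamma t}\sum_kw_ke^{-\theta x_k},\qquad
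\E Y_1(t)\ge v_*t-\frac{\theta\ol\si^2t}2-\frac1\theta\log\sum_kw_ke^{-\theta x_k}.
\end{equation}

\subsection{Infinite systems}
Let $Y^{(N)}$ be the $N$-system started from $(x_1,\ldots,x_N)$. Its particles and gaps decrease with $N$.

\begin{defn}
A configuration $x$ is {\it admissible} if $Y(t):=\lim_NY^{(N)}(t)$ is a.s.\ finite for all $t$. We then call $Y$ the {\it infinite system} started from $x$. A probability measure $\nu$ on admissible configurations is {\it stationary} if $Z(0)\sim\nu$ implies $Z(t)\sim\nu$ for all $t$.
\end{defn}

This is the {\it approximative version} of \cite{S}. It solves \eqref{eq:mass}: the increments of $\La_k^{(N)}$ increase with $N$ and are bounded by \eqref{eq:A}, so the convergence is locally uniform. For $n\le N$, the vector $Y^{(N)}(t+s)$ lies between the $N$-system restarted at time $t$ from $Y(t)$ and the $n$-system restarted from $Y^{(N)}(t)$. Letting $N\to\infty$ and then $n\to\infty$ shows that $Y(t+\cdot)$ is the infinite system started from $Y(t)$. In particular, $Z$ is a Markov process.

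The bounds \eqref{eq:crude} pass to the limit. Since $\sum_kw_kW_k^{-1-\eps}<\infty$, a configuration is admissible if $\limsup_n(\log W_n)/x_n<\infty$, or if $\sup_nW_n<\infty$. If $q_k^+\ge1/2$ for large $k$, it is also enough that $\sum_ne^{-\alpha x_n^2}<\infty$ for all $\alpha>0$; see \cite[Theorem 3.7]{S}. For such $x$, with symmetric collisions, $\si_k=1$ and $\sum g_k^2<\infty$, the process $Y$ is the ranked version of the classical system of named particles \cite[Section 3]{S}.

\section{Comparison with Fans}

\begin{defn}
The {\it fan} $F^N$ is the $N$-system started from $(0,\ldots,0)$. We write $f_N(t)=\E F_1^N(t)$.
\end{defn}

By (F2), any system with at least $n$ particles satisfies
\begin{equation}\label{eq:below}
Y_k(t)\le x_n+F^n_k(t),\qquad k\le n .
\end{equation}
Compare a fan with a new fan started at a later time. By (F3), each $\E\La_k(\cdot)$ is concave. Hence each $\E A_k(\cdot)$ is convex for a fan, and in particular so is $f_N$.

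\begin{lemma}\label{lem:uni}
Let $Y$ have at least $N$ particles. Let $F=F^N$ have gaps $Z^F$, and put $D_k=Y_k-F_k$ for $k\le N$.

(i) The function $\max_kD_k$ is nonincreasing in time, and $D_j\ge\min(D_i,D_k)$ whenever $i<j<k$.

(ii) If $\max_{j\le N}D_j(t)>\max_{j\le k}D_j(t)$, then $Z_k(t)\ge Z^F_k(t)$.

(iii) If $D_1(s)>D_1(t)$ for some $s<t$, then $Z_k(t)\le Z_k^F(t)$ for all $k<N$.
\end{lemma}

\begin{lemma}\label{lem:lt}
For each $k$ there is a decreasing function $\rho_k>0$ on $[0,\infty)$ with the following property. Take an $N$-system $Y$ and an $N'$-system $Y'$ with $N\ge N'>k$, and with $Z_j(0)\le Z'_j(0)$ for $j<N'$. Put $J_k=\La_k-\La'_k$. Then
$$
\E\bigl[(Z'_k(t)-Z_k(t))\,\rho_k(Z'_k(t))\bigr]\le\E\bigl[J_k(t+1)-J_k(t)\bigr].
$$
\end{lemma}

So if $Z_k'(t)$ is tight and the right-hand side is small, then $Z'_k(t)-Z_k(t)$ is small in probability.

\begin{lemma}\label{lem:var}
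(i) For a finite or infinite system with deterministic initial condition, $Y_k(t)$ is integrable and $\Var Y_k(t)\le\ol\si^2t$.

(ii) For every $\eps>0$ there is $C_\eps$, independent of $N$ and $t$, such that $f_N'(t+)\le v_*-2\eps$ implies $\Var F_1^N(s)\le C_\eps$ for all $s\le t$.
\end{lemma}

In the rest of this section, Assumption~\ref{A2} holds. For $v\le g$, let
$$
a(v)=\frac{2(g-v)}{\si^2},\qquad\la(v)=\frac{2(g-v)^2}{\si^2}.
$$
For $v<v_*$, let $N_v(t)$ be the least $N$ with $\log W_N\ge\la(v)t$. Since the masses are bounded, $\log W_{N_v(t)}\sim\la(v)t$. Let $\zeta^v(t)$ be the vector of gaps of $F^{N_v(t)}$ at time $t$. Its coordinates are nondecreasing in $v$. The next lemma shows that this fan has speed $v$ near time $t$.

\begin{lemma}\label{lem:fan}
Fix $v<v_*$, $k\ge1$, $T\in\R$. The fan $F=F^{N_v(t)}$ has the following properties as $t\to\infty$.

(i) For $r$ near $1$, $F_k(rt)/t\to\varphi_v(r):=gr-2(g-v)\sqrt r$ in $L^2$. Note that $\varphi_v'(1)=v$.

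(ii) $\E[\La_k(t+T)-\La_k(t)]\to W_k(\ol g_k-v)T$, and $\limsup_t\E(F_1(t+T)-F_1(t)-vT)^2\le C$. The constant $C$ does not depend on $T$, and is uniform over $v\le v_0$ for each $v_0<v_*$.

(iii) $Z_k^F(t+T)$ is tight. For each $\eta>0$, $\lim_{u\to-\infty}\limsup_t\PP(\zeta^u_1(t)>\eta)=0$.

(iv) If $\zeta^v(t)\Ra\nu$ along a sequence and $T>0$, then $Z^F(t+T)\Ra\nu$ along it. Moreover,
$$
\lim_{u\uparrow v,\ u'\downarrow v}\ \limsup_{t\to\infty}\E\bigl[1\wedge(\zeta_k^{u'}(t)-\zeta_k^u(t))\bigr]=0 .
$$
\end{lemma}

\begin{lemma}\label{lem:sand}
Fix $u<v_*$ and $\eps>0$. The following holds for all small enough $\delta>0$, for any infinite system $Y$, and along any sequence of times $t\to\infty$.

(i) If $Y_1(t)-Y_1((1-\delta)t)\le(u-\eps)\delta t$ with high probability, then for each $k$, $Z_k(t)\le\zeta_k^u(t)$ with high probability.

(ii) Suppose $Y_1((1+\delta)t)-Y_1(t)\ge(u+\eps)\delta t$ with high probability, and $Z_j(t)/t\to0$ in probability for all $j$. Then for each $k$, $Z_k(t)\ge\zeta_k^u(t)$ with high probability.
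\end{lemma}

\section{The Gap Process: Classification and Domains of Attraction}

\subsection{The largest stationary distribution}
Suppose the infimum $v_*$ is not attained. This is equivalent to Assumption 1 of \cite{S}: there are $M_1<M_2<\ldots$ with $\ol g_k>\ol g_{M_i}$ for $k<M_i$. Then $\ol g_{M_i}\downarrow v_*$, and the marginals of $\pi^{(M_i)}$ decrease to those of a measure $\pi$. This is the distribution constructed in \cite[Section 4.1]{S}.

\begin{thm}\label{thm:max}
Suppose $v_*$ is not attained. Then $\pi$ is stationary.

(i) If $\sup_nW_n<\infty$, then $Z(t)\Ra\pi$ from every initial configuration.

(ii) If $W_n\to\infty$, then $Z(t)\Ra\pi$ from every configuration with $(\log W_n)/x_n\to0$.
\end{thm}

\subsection{All stationary distributions}
Let $I=\{v\in\R: v<\ol g_n\text{ for all }n\}$. Under Assumption~\ref{A2}, either $I=(-\infty,v_*)$, or $v_*$ is not attained, $v_*=g$, and $I=(-\infty,g]$.

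\begin{thm}\label{thm:main}
Under Assumption~\ref{A2}, there are stationary distributions $\mu_v$, $v\in I$, which are distinct and stochastically increasing in $v$, with $\mu_{v_*}=\pi$ if $v_*\in I$. They have the following properties.

(i) For every admissible $x$ and every $v\in I$, these statements are equivalent:

\quad (a) $(\log W_n)/x_n\to a(v)$ as $n\to\infty$;

\quad (b) $Y_1(t)/t\to v$ in probability as $t\to\infty$;

\quad (c) $Z(t)\Ra\mu_v$ as $t\to\infty$.

(ii) The measure $\mu_v$ is carried by configurations satisfying (a). Every stationary distribution equals $\int_I\mu_v\,m(\md v)$ for a unique probability measure $m$.
\end{thm}

\begin{exm}\label{ex}
Take symmetric collisions, $\si_k=1$, and $\sum g_k^2<\infty$. Then $g=0$ and $a(v)=-2v$. For $v<v_*$, the measure $\bigotimes_k\Exp(2k(\ol g_k-v))$ is stationary by \cite{ST}. Its gaps have summable variances and means asymptotic to $1/(a(v)k)$, so (a) holds a.s. Hence this measure is $\mu_v$. If $v_*\in I$, the same formula gives $\pi$, by \cite[Section 4.2]{S}. This proves the conjecture of \cite{ST} for all drifts considered there, and yields Theorem~\ref{thm:atlas}.
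\end{exm}

\begin{rmk}
With symmetric collisions, Assumption~\ref{A2} covers convergent, periodic, and almost all bounded i.i.d.\ coefficients, provided that $\lim\ol s_n>0$. Under this assumption, the condition in Theorem~\ref{thm:max}(ii) is necessary. We do not classify the stationary distributions when $W_n\to\infty$ and Assumption~\ref{A2} fails. In that case we prove only Theorem~\ref{thm:max}.
\end{rmk}

\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:uni}}
Let $J_k=\La_k-\La_k^F$. While $D_{k+1}>D_k$, we have $Z_k>0$, so $J_k$ is nonincreasing. While $D_{k+1}<D_k$, we have $Z_k^F>0$, so $J_k$ is nondecreasing. Also, $J_0=0$ and $J_N$ is nondecreasing.

Regard the particles with ranks in an interval $[i,j]$ as a system in its own right. Up to constants, its drivers for $Y$ and for $F$ differ by $J_{i-1}/w_i$ at rank $i$, and by $-J_j/w_j$ at rank $j$. So (F1) and (F2) give two rules, in which the condition involving $D_{i-1}$ is dropped if $i=1$.

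\smallskip
{\it Maximum rule.} While $D_{i-1}<D_i$, and either $j=N$ or $D_j>D_{j+1}$, the function $\max_{[i,j]}D$ is nonincreasing.

{\it Minimum rule.} If $j<N$, then while $D_{i-1}>D_i$ and $D_j<D_{j+1}$, the function $\min_{[i,j]}D$ is nondecreasing.
\smallskip

The {\it plateau} of an index is the maximal interval of indices around it on which $D$ is constant.

(i) The first claim is the maximum rule for $[1,N]$. The continuous function
$$
\max_{i<j<k}\bigl(\min(D_i,D_k)-D_j\bigr)
$$
is at most $0$ at time $0$. Suppose that it first reaches a level $d>0$ at time $t_0$, at the triple $(i,j,k)$. Replace $j$ by a minimizer of $D(t_0)$ over $[i,k]$. Then replace $i$ and $k$ by maximizers over $[1,j]$ and $[j,N]$. The three plateaus are disjoint. The middle one has strictly higher neighbors, and the outer ones have strictly lower neighbors. These inequalities persist on some $[s,t_0]$ with $s<t_0$. By the two rules, the function was at least $d$ at time $s$, which is a contradiction.

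(ii) There is $m>k$ with $D_m(t)>D_k(t)$. By (i), $D_{k+1}(t)\ge D_k(t)$.

(iii) Suppose $D(r)$ is nonincreasing in the rank for some $r\in[s,t]$. Then $Z(r)\le Z^F(r)$, and (F3) gives the claim. Otherwise, by (i), at every $r\in[s,t]$ the plateau $[1,p]$ of the index $1$ is followed by a strictly higher value. By the minimum rule, $D_1(r')\ge\min_{[1,p]}D(r')\ge D_1(r)$ for $r'$ slightly larger than $r$. Being continuous, $D_1$ is then nondecreasing on $[s,t]$, contrary to the hypothesis. \qed

\subsection{Proof of Lemma~\ref{lem:lt}}
By (F3), $Z\le Z'$, and each $J_j$ is nondecreasing. Put $b=w_k^{-1}+w_{k+1}^{-1}$. By \eqref{eq:mass}, $Z'_k-Z_k+bJ_k$ is nondecreasing. If $Z'_k$ vanishes somewhere in $[t,t+1]$, then so does $Z'_k-Z_k$, and hence
$$
Z'_k(t)-Z_k(t)\le b\,(J_k(t+1)-J_k(t)).
$$
By \eqref{eq:gap}, this happens if $X_{k+1}-X_k$ falls by $Z'_k(t)$ from its value at time $t$ within unit time. Let $b\rho_k(z)$ be the probability of a fall by $z$, and condition on the past at time $t$. \qed

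\subsection{Proof of Lemma~\ref{lem:var}}
(i) In a finite system, $Y_k(t)$ is a Lipschitz functional of the Brownian paths. By \cite[Chapter 5]{Bog}, it has a Malliavin derivative, which we write as $(\si_jp_j(s))_{j\le N,\,s\le t}$. Its derivative under a perturbation of the drivers in a Cameron--Martin direction $h$ is a.s.\ $\sum_j\int p_j\,\md h_j$, and the Poincar\'e inequality gives
\begin{equation}\label{eq:poin}
\Var Y_k(t)\le\ol\si^2\,\E\int_0^t\sum_jp_j(s)^2\,\md s .
\end{equation}
By (F2), $p_j\ge0$. By (F1), $\sum_jp_j=1$. This proves (i) for finite systems. For an infinite system, the variables $Y^{(N)}_k(t)$ have bounded variances and a finite monotone limit. So their means are bounded, and Fatou's lemma applies.

(ii) Write $F=F^N$, and let $p$ correspond to $F_1(t')$, where $t'\le t$.

{\bf Step 1.} Let $h$ be nondecreasing with $h(0)=0$. Add $h/w_j$ to $X_j$, and subtract $h/w_{j+1}$ from $X_{j+1}$. Adding $h$ to $\La_j$ cancels this perturbation, so by (F4) the perturbation does not lower $F_1$. Hence $p_j/w_j\ge p_{j+1}/w_{j+1}$. It follows that $\sum_jp_j^2\le(\sup_jw_j)\,p_1$, and
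\begin{equation}\label{eq:p1}
\Var F_1(t')\le C\int_0^{t'}\E p_1(s)\,\md s .
\end{equation}

{\bf Step 2.} Let $F'$ be obtained by giving the first particle an extra drift $\delta>0$ during $[s,s+\eta]\subset[0,t']$. By (F2) and (F3), $F'_k-F_k$ is nonnegative and nonincreasing in $k$. Therefore, so is
$$
U_k(r)=e^{\theta F_1(s)}\bigl(e^{-\theta F_k(r)}-e^{-\theta F'_k(r)}\bigr),\qquad r\ge s .
$$
Apply \eqref{eq:ito} to both systems, and use \eqref{eq:abel}. Since $U(s)=0$, we get
$$
\E U_1(t')\le\E\sum_kw_kU_k(t')\le\delta\theta\int_s^{s+\eta}e^{-\gamma(t'-r)}\,\E e^{-\theta(F_1(r)-F_1(s))}\,\md r .
$$
Divide by $\delta\theta\eta$, and let $\delta\to0$ and then $\eta\to0$. By Fatou's lemma and Lebesgue's differentiation theorem, for a.e.\ $s$,
\begin{equation}\label{eq:infl}
\E\bigl[p_1(s)e^{-\theta(F_1(t')-F_1(s))}\bigr]\le e^{-\gamma(t'-s)} .
\end{equation}

{\bf Step 3.} Take $\theta=\eps/\ol\si^2$, so that $\gamma=\theta(v_*-\eps/2)$. Let $\tau=t'-s$ and $K=\sup_{r\le t}\Var F_1(r)<\infty$. By convexity, $F_1(t')-F_1(s)$ has mean at most $(v_*-2\eps)\tau$. On the event that it is at most $(v_*-\eps)\tau$, use \eqref{eq:infl}. On the complement, use $p_1\le1$ and Chebyshev's inequality. This gives
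$$
\E p_1(s)\le e^{-\theta\eps\tau/2}+\min\bigl(1,4K/(\eps\tau)^2\bigr).
$$
By \eqref{eq:p1}, $K\le C'(1+\sqrt K)$, with $C'$ independent of $N$ and $t$. This bounds $K$. \qed

\subsection{Proof of Lemma~\ref{lem:fan}}
(i) Lemma~\ref{lem:upper} gives $\limsup\E F_k(rt)/t\le\varphi_v(r)$. Take $\theta=a(v)/\sqrt r$. For $r$ near $1$, we have $g-\si^2\theta/2<v_*$. So Lemma~\ref{lem:lower}, with a single set of indices, gives
$$
\liminf\E F_1(rt)/t\ge(g-\si^2\theta/2)r-\la(v)/\theta=\varphi_v(r).
$$
Now apply Lemma~\ref{lem:var}(i).

(ii) The convex functions $r\mapsto\E A_k(rt)/t$ converge to $\varphi_v$ near $1$. Hence the one-sided derivatives of $\E A_k$ at $t+O(1)$ converge to $v$. The claims follow from \eqref{eq:A} and Lemma~\ref{lem:var}(ii).

(iii) Consider the window $[t+T-\tau,t+T]$. Let $\omega$ be the oscillation of $X_{k+1}-X_k$ on it, and let $\Delta$ be the increment of $F_1$ over it. If $Z_k^F$ vanishes in the window, then $Z_k^F(t+T)\le\omega$, by \eqref{eq:gap} applied after the last zero. Otherwise, the lowest $k$ particles move as a $k$-system during the window. In that case (F3) gives $\Delta\ge\xi$, where $\xi$ is the final position of the bottom particle of a $k$-particle fan run over the window. Therefore
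$$
\PP\bigl(Z_k^F(t+T)>\eta\bigr)\le\PP(\omega>\eta)+\PP(\Delta\ge\xi).
$$
By (ii), $\limsup_t\E(\Delta-v\tau)^2\le C$. By \eqref{eq:crude} and Lemma~\ref{lem:var}(i), $\xi\ge(v_*-o(1))\tau$ with high probability as $\tau\to\infty$. Taking $\tau$ large and then $\eta$ large proves tightness. For the second claim, fix $\eta$, take $\tau$ small, and let $v\to-\infty$.

(iv) For the first claim, apply Lemma~\ref{lem:lt} to $F$ and to a fan of the same size started at time $T$, both observed at time $t+T$. By (ii), the right-hand side tends to $0$. For the second claim, apply the lemma to $F^{N_u(t)}$ and $F^{N_{u'}(t)}$. The right-hand side tends to $W_k(u'-u)$. For a fixed $v_0\in(v,v_*)$ and $u'\le v_0$, the gap $\zeta_k^{u'}(t)$ is bounded by $\zeta^{v_0}_k(t)$, which is tight. \qed

\subsection{Proof of Lemma~\ref{lem:sand}}
Let $F=F^{N_u(t)}$ and $D=Y-F$. By Lemma~\ref{lem:fan}(i), if $\delta$ is small, then with high probability the increments of $F_1$ over $[(1-\delta)t,t]$ and $[t,(1+\delta)t]$ are within $\eps\delta t/2$ of $u\delta t$.

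In case (i), we get $D_1((1-\delta)t)>D_1(t)$, and Lemma~\ref{lem:uni}(iii) applies. In case (ii), with high probability,
$$
\max_jD_j(t)\ge D_1((1+\delta)t)\ge D_1(t)+\eps\delta t/2>D_1(t)+Y_k(t)-Y_1(t)\ge\max_{j\le k}D_j(t).
$$
So Lemma~\ref{lem:uni}(ii) applies. \qed

\subsection{Proof of Theorem~\ref{thm:max}}
{\bf Step 1.} {\it Stationarity.} We follow \cite[Theorem 4.4]{S}. Couple $z^i\sim\pi^{(M_i)}$ so that $z^i\downarrow z\sim\pi$. Let $Y^i$ be the $M_i$-system started from $z^i$. For $n\le M_i$, its particles and gaps lie between those of the $M_i$-system started from $z$ and the $n$-system started from $z^i$. Let $i\to\infty$ and then $n\to\infty$. We find that $Y^i_1(t)$ and $Z^i(t)$ converge to the monotone limits $Y_1(t)$ and $Z(t)$ defined by $z$. Since $Y_1^i\le X_1$ and $\E Y_1^i(t)=\ol g_{M_i}t\ge v_*t$, Fatou's lemma shows that $Y_1(t)$ is finite. Thus $z$ is a.s.\ admissible, and $Z(t)\sim\pi$.

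For any admissible $x$, the gaps are bounded by those of the $M_i$-system. So $Z(t)$ is tight and its limit points are dominated by $\pi$, as in \cite[Theorem 4.6]{S}. It remains to find a lower bound.

{\bf Step 2.} {\it If $N=N(t)\to\infty$ and $\log W_N=o(t)$, then the gaps of $F^N(t)$ converge weakly to $\pi$.} By \eqref{eq:crude} with small $\theta$, we have $f_N(t)\ge v_*t-o(t)$. By concavity and \eqref{eq:A}, the fan satisfies
$$
\E[\La_k(t+1)-\La_k(t)]\le\E\La_k(t)/t\le W_k(\ol g_k-v_*)+o(1).
$$
Apply Lemma~\ref{lem:lt} to the fan and the stationary $M_i$-system. The right-hand side is at most $W_k(\ol g_{M_i}-v_*)+o(1)$. The $k$th marginals of $\pi^{(M_i)}$ are tight in $i$. Letting $t\to\infty$ and then $i\to\infty$ proves the claim.

{\bf Step 3.} {\it Proof of (i).} The gaps of $Y^{(N)}$ dominate those of $F^N$. Choose $N(t)\to\infty$ so fast that $Z_k^{(N(t))}(t)-Z_k(t)\to0$ in probability for every $k$, and apply Step 2.

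{\bf Step 4.} {\it Proof of (ii).} By hypothesis, we can choose $l=l(t)$ with $\log W_l=o(t)$ and $x_l/t\to\infty$. Let $m$ be the least index with $W_m\ge W_l+1$, and $N$ the least with $W_N\ge2W_m$. Then $\log W_N=o(t)$. Apply It\^o's formula as in \eqref{eq:ito} to the particles above rank $l$ in the approximating systems. The remaining collision term is nonpositive, so
$$
\E e^{-Y_m(t)}\le\E\sum_{k>l}w_ke^{-Y_k(t)}\le e^{Ct}\sum_{k>l}w_ke^{-x_k}\le e^{Ct-x_l/2}\sum_kw_ke^{-x_k/2}.
$$
The last sum is finite. Hence $Y_m(t)/t\to\infty$ in probability.

For $F=F^N$, we have $F_1(t)\ge-Ct$ with high probability, by \eqref{eq:crude}. The ranks above $m$ carry at least half of the mass of $F$, so $F_m\le2A_N-F_1$, where $A_N$ refers to $F$. Hence $F_m(t)\le Ct$ with high probability, and $D_m(t)/t\to\infty$ in probability. For fixed $k$, on the other hand, $\max_{j\le k}D_j(t)\le Y_k(t)-F_1(t)\le Ct$ with high probability, because $Y_1\le X_1$ and the gaps are tight. By Lemma~\ref{lem:uni}(ii), $Z_k(t)\ge Z_k^F(t)$ with high probability. Step 2 completes the proof. \qed

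\subsection{Proof of Theorem~\ref{thm:main}}
Write $\xi_n=\log W_n$. For a deterministic initial configuration, write $y(t)=\E Y_1(t)$. By Lemma~\ref{lem:var}(i), (b) is equivalent to $y(t)/t\to v$. By \eqref{eq:A}, we always have
\begin{equation}\label{eq:speed}
\limsup_{t\to\infty}y(t)/t\le v_* .
\end{equation}

{\bf Step 1.} {\it Construction of a stationary distribution with speed $v<v_*$.} By Lemma~\ref{lem:fan}(iii), $\zeta^v(t_j)\Ra\mu_v$ for some measure $\mu_v$ and some $t_j\to\infty$. Let $Y^j$ be the fan $F^{N_v(t_j)}$ viewed from time $t_j$ on, shifted so that $Y_1^j(0)=0$. Let $Y^{j,n}$ be the $n$-system started from its lowest $n$ particles. Fix $T>0$. We claim that, for each $k$,
\begin{equation}\label{eq:local}
Y_k^{j,n}(T)-Y_k^j(T)\to0\quad\text{in probability, as $j\to\infty$ and then $n\to\infty$.}
\end{equation}
Probabilistic estimates in the proof of this claim refer to the same iterated limit.

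Let $\tau=\xi_n/\la(v)$. By \eqref{eq:below}, $Y_1^j(\tau)\le Y_n^j(0)+F_1^n(\tau)$, where $F^n$ uses the Brownian increments after $t_j$. Lemma~\ref{lem:fan}(ii) gives $Y_1^j(\tau)/\tau\to v$ in probability. Lemmas~\ref{lem:upper} and~\ref{lem:var}(i) give $F_1^n(\tau)\le(2v-g+o(1))\tau$ with high probability. Since $v<g$, there is $c>0$ such that $Y_n^j(0)\ge c\xi_n$ with high probability.

Apply this at the largest index $m$ with $W_m\le W_n/2$. We get $A_n^j(0)\ge Y_m^j(0)/2\ge c\xi_n/3$ with high probability. By Lemma~\ref{lem:fan}(ii), $\La_n^j(T)/W_n$ is bounded in probability. So \eqref{eq:A} gives $\min_{[0,T]}Y_n^j\ge c\xi_n/4$ with high probability. For $\theta>4/c$, it follows that
\begin{equation}\label{eq:bdry}
\int_0^Te^{-\theta Y_n^j}\,\md\La_n^j\to0\quad\text{in probability.}
\end{equation}
The sum $U=\sum_{k\le n}w_k(e^{-\theta Y_k^j}-e^{-\theta Y_k^{j,n}})$ has nonnegative terms, and $U(0)=0$. By \eqref{eq:ito},
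$$
\md U\le CU\,\md s+\theta e^{-\theta Y_n^j}\md\La_n^j+\md M .
$$
Stop when the integral in \eqref{eq:bdry} reaches a small level, and take expectations. This shows that $U(T)\to0$ in probability. Since $Y_k^j(T)$ is tight, \eqref{eq:local} follows.

By (F1), $Y^{j,n}(T)\Ra Y^{(n)}(T)$ as $j\to\infty$, where $Y^{(n)}$ starts from $\mu_v$. Since $Y_1^{j,n}(T)\ge Y_1^j(T)$ and the latter is tight, $Y(T)=\lim_nY^{(n)}(T)$ is finite. By \eqref{eq:local}, $Y^j(T)\Ra Y(T)$. Lemma~\ref{lem:fan}(iv) now shows that $\mu_v$ is stationary, and Lemma~\ref{lem:fan}(ii) gives
\begin{equation}\label{eq:tight}
\sup_{T\ge0}\E(Y_1(T)-vT)^2<\infty\qquad\text{when }Z(0)\sim\mu_v .
\end{equation}

{\bf Step 2.} {\it If $v<v_*$ and $Y_k(t)/t\to v$ in probability for every $k$, then $Z(t)\Ra\mu_v$.} Take $u<v<u'<v_*$. By Lemma~\ref{lem:sand}, $\zeta_k^u(t)\le Z_k(t)\le\zeta_k^{u'}(t)$ with high probability. The variable $\zeta_k^v(t)$ lies in the same interval. By Lemma~\ref{lem:fan}(iv), $Z_k(t)-\zeta_k^v(t)\to0$ in probability. Applying this to the stationary system of Step 1 shows that $\zeta^v(t)\Ra\mu_v$ as $t\to\infty$. Applying it to $Y$ then proves the claim.

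The measures $\mu_v$ increase with $v$, because $\zeta^v(t)$ does. They are distinct by \eqref{eq:tight}. If $v_*\in I$, set $\mu_{v_*}=\pi$. By Step 1 of the previous proof, it dominates every $\mu_v$, and hence differs from each $\mu_v$ with $v<v_*$.

{\bf Step 3.} {\it (a) implies (b) and (c).} If $v=v_*$, then $a(v)=0$. In this case, (b) follows from \eqref{eq:crude} and \eqref{eq:speed}, and (c) is Theorem~\ref{thm:max}(ii).

Let $v<v_*$. For $\theta>a(v)$, the sum $\sum_kw_ke^{-\theta x_k}$ is finite. Lemma~\ref{lem:lower}, with $\theta\downarrow a(v)$, gives $\liminf y(t)/t\ge v$. Next, use \eqref{eq:below} with $n=N_v(t)$:
$$
\limsup\E Y_k(t)/t\le\la(v)/a(v)+\varphi_v(1)=(g-v)+(2v-g)=v .
$$
Thus $Y_k(t)/t\to v$ in probability for every $k$, and Step 2 applies.

{\bf Step 4.} {\it (b) implies (a).} Write $a=a(v)$. For $\la>0$, use $x_n\ge y(t)-f_n(t)$ at $t=\xi_n/\la$. By Lemma~\ref{lem:upper},
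$$
\liminf_nx_n/\xi_n\ge(v-g+\si\sqrt{2\la})/\la .
$$
If $v=g$, let $\la\to0$ to get (a). Otherwise $v<v_*$, and $\la=\la(v)$ gives $\liminf x_n/\xi_n\ge1/a$.

Suppose that $x_n\ge(1+\kappa)\xi_n/a$ along a subsequence, for some $\kappa>0$. Put $\ell_1=\xi_n$ and $\ell_2=(1+\kappa)\xi_n$. Take $\theta_1<a<\theta_2$ close to $a$, and let $K_1=\{k<n\}$ and $K_2=\{k\ge n\}$. We have $x_k\ge(1-o(1))\xi_k/a$ as $k\to\infty$, and $x_k\ge\ell_2/a$ on $K_2$. Comparing sums with integrals, and splitting $K_2$ where $\xi_k$ passes $\ell_2$, we obtain
$$
\log\sum_{k\in K_i}w_ke^{-\theta_ix_k}\le(1-\theta_i/a+o(1))\,\ell_i,\qquad i=1,2 .
$$
Apply Lemma~\ref{lem:lower} at the time $t$ given by $\si^2t/2=(1+\kappa/2)\xi_n/a^2$. Take $u_i$ arbitrarily close to $g-\si^2\theta_i/2=v+\si^2(a-\theta_i)/2$. Along the subsequence,
$$
y(t)-vt\ge\min_{i=1,2}\,(a-\theta_i)\left(\frac{(1+\kappa/2)\xi_n}{a^2}-\frac{\ell_i}{a\theta_i}\right)-o(t).
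$$
For $\theta_1,\theta_2$ close enough to $a$, both terms in the minimum are positive multiples of $t$. This contradicts (b).

{\bf Step 5.} {\it (c) implies (b).} Fix $\eps>0$. Let $u=v-\eps$, and take $\delta$ from Lemma~\ref{lem:sand}. Suppose that $y(t)-y((1-\delta)t)\le(v-3\eps)\delta t$ along a sequence $t\to\infty$. Lemmas~\ref{lem:var}(i) and~\ref{lem:sand}(i) then give $\mu_v\preceq\mu_u$, which is false. So the opposite inequality holds for all large $t$. The function $y$ is locally bounded, since $y(t)-g_1t$ is finite and monotone. Summing along geometric progressions gives $\liminf y(t)/t\ge v-3\eps$.

If $v<v_*$, the same argument with $u=v+\eps<v_*$ and Lemma~\ref{lem:sand}(ii) gives $\limsup y(t)/t\le v+3\eps$. If $v=v_*$, use \eqref{eq:speed}. This completes the proof of (i).

{\bf Step 6.} {\it Classification.} Let $Z(0)\sim\nu$, where $\nu$ is stationary. Each $\La_n$ has stationary nonnegative increments. By the ergodic theorem, $Y_1(t)/t$ converges a.s.\ to a limit $V\in[-\infty,\infty)$. By Lemma~\ref{lem:var}(i), $V=V(x)$ is a function of the initial configuration. Since $V(Z(t))=V(Z(0))$ a.s., conditioning $\nu$ on an event determined by $V$ gives another stationary distribution. We show that $V\in I$ a.s. By \eqref{eq:speed}, $V\le\ol g_n$ for all $n$, so two cases must be excluded.

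Suppose that, after conditioning, $V=\ol g_n$ a.s. Since $A_n-Y_1$ is stationary, \eqref{eq:A} gives $\La_n(t)/t\to0$ in probability. The ergodic theorem then gives $\E\La_n(1)=0$. But by \eqref{eq:gap}, $\La_n(1)>0$ whenever $X_{n+1}-X_n$ falls by more than $Z_n(0)$ during $[0,1]$. This event has positive probability.

Suppose that, after conditioning, $V=-\infty$ a.s. The increments of $Y_1$ are stationary, so Lemma~\ref{lem:sand}(i) applies for every $u<v_*$. Let $u\to-\infty$ and use Lemma~\ref{lem:fan}(iii). We get $Z_1(t)=0$ a.s.\ for each $t$. This is impossible, since $Z_1$ is continuous with quadratic variation $(\si_1^2+\si_2^2)t$.

So for $\nu$-a.e.\ $x$, statement (b) holds with $v=V(x)\in I$. By (i), the gap process started from $x$ converges to $\mu_{V(x)}$. Stationarity and dominated convergence give
$$
\nu=\int\mu_{V(x)}\,\nu(\md x).
$$
For $\nu=\mu_v$ with $v<v_*$, \eqref{eq:tight} gives $V=v$, so (a) holds $\mu_v$-a.s. If $v_*\in I$, then $\pi$ dominates every $\mu_v$, and $a(v)\to0$ as $v\uparrow v_*$. Hence (a) also holds $\pi$-a.s., with $v=v_*$. The measures $\mu_v$ are thus carried by disjoint level sets of one measurable function of $x$, so the mixing measure is unique. \qed

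\section{Appendix: Technical Lemmata}

Assumption~\ref{A2} holds in this section. For a finite system, let $n(s,y)$ be the number of particles in $(-\infty,y]$ at time $s$, and let $R(s,y)=W_{n(s,y)}$, with $W_0=0$. Take $\chi(s,y)\ge0$ of class $C^2$, which decays exponentially, together with its derivatives, as $y\to\infty$. Put
$$
S(s)=\int R(s,y)\chi(s,y)\,\md y=\sum_kw_k\int_{Y_k(s)}^\infty\chi(s,y)\,\md y,\qquad
\mathcal L_n=\partial_s+\ol g_n\partial_y+\tfrac12\ol s_n\partial_y^2 .
$$
The collision terms cancel in It\^o's formula, and
\begin{equation}\label{eq:R}
\md S=\left(\int R\,\mathcal L_{n(s,y)}\chi\,\md y\right)\md s-\sum_kw_k\si_k\chi(s,Y_k)\,\md B_k .
\end{equation}
This is a weighted form of the identity behind hydrodynamic limits of rank-based systems; compare \cite{DSVZ}.

\begin{lemma}\label{lem:lower}
For $i=1,2$, fix $\theta_i>0$ and $u_i<\min(v_*,\,g-\si^2\theta_i/2)$. There is $C$ such that, for every finite or infinite system and every partition of its indices into $K_1$ and $K_2$,
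$$
\E Y_1(t)\ge\min_i\,(u_it+b_i)-C\log(2+t),\qquad b_i=-\frac1{\theta_i}\log\sum_{k\in K_i}w_ke^{-\theta_ix_k}.
$$
An empty $K_i$ is omitted from the minimum.
\end{lemma}

\begin{proof}
By monotone convergence, it is enough to treat finite systems. Let $h_i=\theta_i(y-b_i-u_is)$. For $\eta>0$,
$$
\mathcal L_ne^{-\eta h_i}=\eta\theta_i\bigl(u_i-\ol g_n+\eta\theta_i\ol s_n/2\bigr)e^{-\eta h_i}.
$$
For a small fixed $\eta\in(0,1/2)$, this is nonpositive for all $n$. With $1$ in place of $\eta$, it is nonpositive for $n$ at least some $n_0$, and it is at most $Ce^{-h_i}$ for all $n$. Take
$$
\chi=\Bigl(\sum_i\bigl(e^{h_i}+e^{\eta h_i}\bigr)\Bigr)^{-1}.
$$
This is a concave increasing function of the quantities $e^{-h_i}$ and $e^{-\eta h_i}$. By the chain rule,
$$
\mathcal L_n\chi\le C\,1(n<n_0)\sum_i\chi^2e^{h_i}\le C\,1(n<n_0)\sum_i\min\bigl(e^{-h_i},e^{(1-2\eta)h_i}\bigr).
$$
The last sum has a bounded integral in $y$, so the drift in \eqref{eq:R} is bounded above by a constant. Since $\chi\le e^{-h_i}$, the choice of $b_i$ gives $S(0)\le\sum_i\theta_i^{-1}$. Hence $\E S(t)\le C(1+t)$.

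Let $m=\min_i(u_it+b_i)$ and $c=\eta\min_i\theta_i$. If $Y_1(t)+1\le m$, then
$$
S(t)\ge\chi(t,Y_1(t)+1)\ge\tfrac14e^{c(m-Y_1(t)-1)}.
$$
Thus $\E e^{c(m-Y_1(t)-1)}\le1+4\E S(t)$, and Jensen's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:upper}
Suppose $t\to\infty$ and $(\log W_N)/t\to\la>0$. Then, for every $k$,
$$
\limsup\E F_k^N(t)/t\le g-\si\sqrt{2\la}.
$$
\end{lemma}

\begin{proof}
Take $u\in(g-\si\sqrt{2\la},\,g)$, and let $p=(g-u)/\si^2$. Choose $\la'$ with $\si^2p^2/2<\la'<\la$. With $z=y-us$ and a large constant $\ell$, set
$$
\chi(s,y)=e^{-pz}\psi(z),\qquad\psi(z)=(1-z^2/\ell^2)_+^3 .
$$
We have $\psi''\ge-C\ell^{-2}\psi$ with an absolute constant $C$. Also, $\psi+|\psi'|+|\psi''|\le C_\ell(\psi+(\psi'')_+)$, because $\psi''$ is positive and dominates $|\psi'|$ near the ends of the support. By Assumption~\ref{A2}, there are $\eps_n\to0$ such that
$$
e^{pz}\mathcal L_n\chi\ge\tfrac12\si^2\psi''-\tfrac12\si^2p^2\psi-\eps_n(\psi+|\psi'|+|\psi''|).
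$$
Choosing $\ell$ large, and then $n_0$ large, we get $\mathcal L_n\chi\ge-\la'\chi$ for $n\ge n_0$. So the drift in \eqref{eq:R} is at least $-\la'S-C$. Since the masses are bounded, the quadratic variation of $S$ grows at rate at most
$$
C\sum_kw_k\chi(s,F_k^N)^2=-C\int R\,\partial_y(\chi^2)\,\md y\le C'S .
$$
Note that $S(0)=cW_N$ for some $c>0$. Let $\tau=\inf\{s:S(s)\le t\}$. It\^o's formula gives
$$
\log S(t\wedge\tau)\ge\log W_N-\la't-C+M(t\wedge\tau),
$$
where $M$ is a martingale with $\langle M\rangle_{t\wedge\tau}\le C$. Since $\la'<\la$, we have $\tau>t$ with high probability. On this event, $t<S(t)\le CR(t,ut+\ell)$, which for large $t$ forces $F_k^N(t)\le ut+\ell$. Apply Lemma~\ref{lem:var}(i), and let $u\downarrow g-\si\sqrt{2\la}$.
\end{proof}

\end{document}
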